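\documentclass[11pt]{article}
\usepackage{amsthm,fullpage}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A Characterization of Locality for the Number of Colorings\\ and for Antiferromagnetic Potts Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Borgs, Chayes, Kahn and Lov\'asz proved that for $q>2\Delta$, the exponential growth rate of the number of proper $q$-colorings converges along every Benjamini--Schramm convergent sequence of graphs of maximum degree at most $\Delta$.
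We determine the exact range of this phenomenon: for all $q,\Delta\geq 3$, convergence holds along all such sequences of $q$-colorable graphs if and only if $q\geq\Delta$.
More generally, the free energy of the antiferromagnetic Potts model with weight $1-p$ on monochromatic edges has this property if and only if $q\geq p\Delta$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A sequence of graphs of bounded degree is called \emph{convergent}, in the sense of Benjamini and Schramm \cite{BS}, if for every $r$ the ball of radius $r$ around a random vertex converges in distribution.
A graph parameter is called \emph{local} if it converges along every such sequence.
These are the parameters that can be estimated by inspecting a bounded part of an arbitrarily large graph, and recognizing them is a basic problem in the theory of graph limits.
A standard test case is the logarithm of the number of proper $q$-colorings, divided by the number of vertices.
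Borgs, Chayes, Kahn and Lov\'asz \cite{BCKL} showed that it is local on graphs of maximum degree $\Delta$ when $q>2\Delta$.
This leaves the question of how many colors are really needed.

The purpose of this paper is to answer that question for every $\Delta$, and at every temperature.
We consider the antiferromagnetic Potts model, in which each monochromatic edge has weight $1-p$, so that $p=1$ gives proper colorings.
Our characterization (Theorem \ref{thm:main}) states that the free energy is local if and only if $p\Delta\leq q$.
For colorings the condition is $q\geq\Delta$.
It includes the case $q=\Delta$, in which even the regular tree has several Gibbs measures \cite{BW}, so locality persists beyond the range in which correlations decay under all boundary conditions.
To reach this case we allow vertices to stay uncolored at a small weight $\lambda$.
We show that the resulting model has a spectral gap of at least $\lambda/2$, deduce that it is approximated by a local algorithm, and then let $\lambda$ tend to zero.

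Several earlier works should be mentioned.
First, Ab\'ert and Hubai \cite{AH} obtained locality from the location of chromatic roots, for real $q$ larger than a constant multiple of $\Delta$.
Decay of correlations and absence of complex zeros are the usual routes to locality; for colorings of general graphs they are available when $q\geq1.809\Delta$ and $\Delta\geq125$, and slightly below $11\Delta/6$ for all $\Delta\geq3$ \cite{CFGZZ,SS}.
Bandyopadhyay and Gamarnik \cite{BG} reached $q\geq\Delta+1$ for regular graphs of large girth.
Secondly, Mizgerd \cite{Miz} recently proved rapid mixing of the Glauber dynamics for $q\geq\Delta+2$, by means of his tree dynamics and an inequality for $3$-colorings.
That inequality is an essential input here, and we quote it without proof (Theorem \ref{thm:three}).
Our passage from pairs to triples of colors also follows his argument; the extensions to uncolored vertices and to positive temperature are proved below.
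Thirdly, the failure of locality for $p\Delta>q$ comes from a known instability on random bipartite graphs, studied by Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV}.
We include a proof of this direction, but the main contribution is the other one.

The paper is arranged in the following way.
Section \ref{sec:prelim} fixes terminology.
In Section \ref{sec:dynamics}, we extend the tree dynamics and bound its spectral gap.
Section \ref{sec:lemmas} constructs the sequences that obstruct locality, and proves a lemma on completing partial colorings.
The characterization is stated and proved in Section \ref{sec:main}.
Section \ref{sec:special} treats some special cases: the range $p\Delta<q$, where the random coloring itself converges; regular graphs of large girth; and estimation from samples.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Graphs}

Graphs $G=(V,E)$ are finite, simple and nonempty unless stated otherwise, and $n=|V|$.
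We identify an induced subgraph with its vertex set.
The \emph{$r$-ball} at $v$ is the subgraph induced by the vertices at distance at most $r$ from $v$, rooted at $v$.
A sequence of graphs of bounded degree is \emph{convergent} if, for every $r$ and every rooted graph, the proportion of vertices whose $r$-ball is isomorphic to that rooted graph converges.
It \emph{converges to the $d$-regular tree} if, for every $r$, the proportion of vertices whose $r$-ball is the $r$-ball of that tree tends to one.

\subsection{Potts Models and Partial Colorings}

Throughout the paper we fix integers $q\geq3$ and $\Delta\geq3$ and a real number $0<p\leq1$.
Put $[q]=\{1,\dots,q\}$ and $\Sigma=[q]\cup\{0\}$.
In a \emph{configuration} $\sigma\in\Sigma^V$, a vertex is \emph{blank} if its value is $0$, and an edge is \emph{monochromatic} if its ends have the same nonzero value.
Let $n_0(\sigma)$ and $m(\sigma)$ be the numbers of blank vertices and of monochromatic edges.
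For $\lambda\geq0$, with the convention $0^0=1$, put
\[
W_\lambda(\sigma)=\lambda^{n_0(\sigma)}(1-p)^{m(\sigma)},\qquad
Z_\lambda(G)=\sum_\sigma W_\lambda(\sigma),\qquad
\mu_\lambda=W_\lambda/Z_\lambda(G).
\]
Thus $Z_0(G)$ is the partition function of the antiferromagnetic Potts model, and it is the number of proper $q$-colorings when $p=1$.
We call $G$ \emph{admissible} if its maximum degree is at most $\Delta$ and $Z_0(G)>0$.
The latter condition is automatic for $p<1$, and means that $G$ is $q$-colorable for $p=1$.
The \emph{free energy} of an admissible graph is
\[
F(G)=\frac1n\log Z_0(G).
\]

Let $\mu$ be a probability measure on $\Sigma^V$.
Its marginal on $\Lambda\subset V$ is denoted by $\mu|_\Lambda$.
A \emph{pinning} is a pair $(\Lambda,\tau)$ with $\tau\in\Sigma^\Lambda$ and $\mu|_\Lambda(\tau)>0$, and $\mu^\tau$ is the corresponding conditional measure.
For $c=(c_v)_{v\in V}$ with $c_v\geq0$, a function $f:\Sigma^V\to\mathbb R$ is \emph{$c$-Lipschitz} if changing the value at a vertex $v$ changes $f$ by at most $c_v$.

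We write $H$ for entropy and $\KL{\nu}{\mu}$ for relative entropy.
We use the chain rule and the convexity of relative entropy, and the standard inequality
\begin{equation}
\label{eq:DV}
\E_\nu f\leq\KL{\nu}{\mu}+\log\E_\mu e^f .
\end{equation}

\section{Generalization of the Tree Dynamics to Partial Colorings}
\label{sec:dynamics}

In this section we fix $\lambda>0$ and a pinning $(\Lambda,\tau)$, and put $\mu=\mu_\lambda^\tau$.
Deleting blank pinned vertices, or edges between pinned vertices, does not change the law of the other vertices.
We therefore assume that there are none.
Inner products and norms are those of $L^2(\mu)$.

\subsection{Definition}
\label{subsec:def}

In Sections \ref{subsec:def} and \ref{subsec:hard} we take $p=1$ and put no restriction on the degrees.
Let $\Omega$ be the support of $\mu$, and let $f:\Omega\to\mathbb R$.

Let $\alpha\subset[q]$ be a pair of colors.
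A \emph{free $\alpha$-tree} of $\sigma\in\Omega$ is a connected component of $\sigma^{-1}(\alpha)$ that is a tree and has no pinned vertex.
Exchanging the two colors on it gives a configuration with the same weight and the same free $\alpha$-trees.
These exchanges partition $\Omega$ into \emph{$\alpha$-cubes}.
On a cube $C$ we encode the two colorings of each free $\alpha$-tree $T$ by a sign $\xi_T$, and expand
\[
f|_C=\sum_S\hat f_C(S)\chi_S,\qquad \chi_S=\prod_{T\in S}\xi_T,
\]
where $S$ runs over the sets of free $\alpha$-trees.
Fix a linear order on the subsets of $V$ in which smaller sets come first, and let $T_S$ be the first member of $S\neq\emptyset$.

For an unpinned vertex $v$ and $\sigma\in\Omega$ with $\sigma(v)\neq0$, let $\sigma^v$ be obtained by making $v$ blank.
Note that $\mu(\sigma^v)=\lambda\mu(\sigma)$.

\begin{defn}
\label{defn:L}
The operator $A_\alpha$ acts on each $\alpha$-cube by $A_\alpha\chi_\emptyset=0$ and $A_\alpha\chi_S=\chi_S/|T_S|$ for $S\neq\emptyset$.
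For an unpinned vertex $v$ and $a\in[q]$, the operator $B_{v,a}$ is given by
\[
B_{v,a}f(\sigma)=\frac\lambda2\bigl(f(\sigma)-f(\sigma^v)\bigr),\qquad
B_{v,a}f(\sigma^v)=\frac12\bigl(f(\sigma^v)-f(\sigma)\bigr)
\]
for all $\sigma\in\Omega$ with $\sigma(v)=a$, and $B_{v,a}f=0$ at all other points.
We put
\[
L=\sum_\alpha A_\alpha+\sum_{v,a}B_{v,a}.
\]
\end{defn}

All these operators are self-adjoint and positive semidefinite.
The operators $A_\alpha$ are those of \cite{Miz}.
For a function $\varphi$ of free $\alpha$-trees, which may also depend on the cube, and a function $\psi$ of configurations, put
\begin{align*}
Q_\alpha[\varphi]&=\sum_C\mu(C)\sum_{S\neq\emptyset}\varphi(T_S)\frac{\hat f_C(S)^2}{|T_S|^2},\\
R_{v,a}[\psi]&=\frac\lambda4\sum_{\sigma:\,\sigma(v)=a}\mu(\sigma)\psi(\sigma)\bigl(f(\sigma)-f(\sigma^v)\bigr)^2 .
\end{align*}
We specify $\varphi$ by an expression in the variable $T$.
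Both quantities are linear and monotone in the bracketed argument, and
\begin{equation}
\label{eq:diag}
\begin{aligned}
\|A_\alpha f\|^2&=Q_\alpha[1],&\ip{f}{A_\alpha f}&=Q_\alpha[\,|T|\,],\\
\|B_{v,a}f\|^2&=R_{v,a}[1+\lambda],\qquad&\ip{f}{B_{v,a}f}&=R_{v,a}[2].
\end{aligned}
\end{equation}

\subsection{Fundamental Properties}
\label{subsec:hard}

We use the following result, in which $\partial_JT$ is the set of edges of $J$ with exactly one end in $T$:

\begin{thm}[{Mizgerd \cite[Lemma 2.2]{Miz}}]
\label{thm:three}
Let $J$ be a graph and $\Gamma$ a set of three colors.
Pin some vertices of $J$ to colors in $\Gamma$, in a way that extends to a proper $\Gamma$-coloring.
Define $A_\alpha$ and $Q_\alpha$ as above for the uniform measure on these extensions.
Then every function $f$ satisfies
\[
\Bigl\|\sum_{\alpha\subset\Gamma}A_\alpha f\Bigr\|^2\geq\sum_{\alpha\subset\Gamma}Q_\alpha\Bigl[\frac{|T|+2-|\partial_JT|}{2}\Bigr].
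\]
\end{thm}

\begin{rem}
In \cite{Miz} the pinned vertices are called marked, the measure is uniform on all proper $3$-colorings, and $f$ is expanded in the signs of all two-colored components.
Since the operators never change a marked vertex, the form above follows by extending $f$ by zero and applying Parseval's identity in the signs of the components that are not free trees.
\end{rem}

By (\ref{eq:diag}), the inequality is equivalent to
\begin{equation}
\label{eq:cross}
\sum_{\alpha\neq\beta}\ip{A_\alpha f}{A_\beta f}\geq\sum_{\alpha}Q_\alpha\Bigl[\frac{|T|-|\partial_JT|}{2}\Bigr],
\end{equation}
where the first sum is over ordered pairs.
The next lemma says that the blank value is worth exactly $\lambda$ additional colors:

\begin{lem}
\label{lem:hard}
We have
\[
\|Lf\|^2\geq\sum_\alpha Q_\alpha\Bigl[\frac12\sum_{v\in T}(q+\lambda-\deg v)\Bigr]+\sum_{v,a}R_{v,a}[q+\lambda-\deg v].
\]
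\end{lem}
\begin{proof}
We expand $\|Lf\|^2$.
The diagonal terms are given by (\ref{eq:diag}).
The following pairs of operators commute: $A_\alpha$ and $A_\beta$ for $\alpha\cap\beta=\emptyset$; $A_\alpha$ and $B_{v,a}$ for $a\notin\alpha$; and $B_{u,a}$ and $B_{v,b}$ for $u\neq v$, unless $a=b$ and $uv\in E$.
Since they are positive semidefinite, their cross terms are nonnegative.
The remaining cross terms form three families.
For $i\in\Sigma$, let $e_i(X)$ denote the number of edges from $X$ to vertices outside $X$ with value $i$.

First, let $\Gamma\subset[q]$ be a triple.
Condition on the set $J=\sigma^{-1}(\Gamma)$ and on the values outside it.
The conditional measure is uniform on the proper $\Gamma$-colorings of $J$ that extend the pinning.
Thus (\ref{eq:cross}) gives
\begin{equation}
\label{eq:fam1}
\sum_{\alpha,\beta\subset\Gamma,\ \alpha\neq\beta}\ip{A_\alpha f}{A_\beta f}\geq\sum_{i\in\Gamma}Q_{\Gamma\setminus\{i\}}\Bigl[\frac{|T|-e_i(T)}2\Bigr].
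\end{equation}

Secondly, let $\alpha=\{a,b\}$, let $v$ be unpinned, and let $e(T,v)$ be the number of edges between $T$ and $v$.
We claim that
\begin{multline}
\label{eq:fam2}
2\ip{A_\alpha f}{B_{v,a}f+B_{v,b}f}+2\ip{B_{v,a}f}{B_{v,b}f}\\
\geq Q_\alpha\Bigl[\frac{\lambda\one_{v\in T}-\one_{\sigma(v)=0}\,e(T,v)}2\Bigr]+R_{v,a}[1-e_b(v)]+R_{v,b}[1-e_a(v)].
\end{multline}
Configurations with $\sigma(v)\notin\{a,b,0\}$ contribute nothing to either side.
Divide the others into classes according to the set $U=\sigma^{-1}(\alpha)\setminus\{v\}$ and the values outside $U\cup\{v\}$.
The three operators act within each class, so we may work in a single class.
After rescaling, its configurations have weight $\lambda$ if $v$ is blank and weight $1$ otherwise.

With these weights, every term of (\ref{eq:fam2}) equals $\lambda$ times its value at $\lambda=1$.
Indeed, $A_\alpha$ does not depend on $\lambda$, and
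\[
\ip{g}{B_{v,a}f}=\frac\lambda2\sum_{\sigma(v)=a}\bigl(g(\sigma)-g(\sigma^v)\bigr)\bigl(f(\sigma)-f(\sigma^v)\bigr)
\]
for every $g$.
The product of $B_{v,a}f$ and $B_{v,b}f$ vanishes unless $v$ is blank, and there it does not depend on $\lambda$.
In the term $Q_\alpha$, the factor $\lambda$ comes from the bracket if $v$ is colored and from the weight if $v$ is blank.
In the last two terms it is part of the definition.

Hence we may assume that $\lambda=1$.
Let $J$ be the subgraph induced by $U\cup\{v\}$, together with a new vertex that is pinned to $0$ and joined to all of $U$.
The class is then the set of proper colorings of $J$ with the three colors $a,b,0$ that extend the pinning.
The only possible free $\{a,0\}$-tree is $\{v\}$.
The corresponding operator is $B_{v,a}$, this tree has $e_b(v)$ boundary edges, and $Q_{\{a,0\}}[\varphi]=R_{v,a}[2\varphi]$.
The same holds with $a$ and $b$ exchanged.
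A free $\alpha$-tree satisfies $|\partial_JT|=|T\setminus\{v\}|+\one_{\sigma(v)=0}\,e(T,v)$.
Thus (\ref{eq:fam2}) is precisely (\ref{eq:cross}) for $J$.

Thirdly, let $u$ and $v$ be adjacent and unpinned.
The product of $B_{u,a}f$ and $B_{v,a}f$ vanishes unless both vertices are blank.
Applying $2xy\geq-x^2-y^2$ at those configurations gives
\begin{equation}
\label{eq:fam3}
2\ip{B_{u,a}f}{B_{v,a}f}\geq-R_{u,a}[\one_{\sigma(v)=0}]-R_{v,a}[\one_{\sigma(u)=0}].
\end{equation}

Now add the diagonal terms and all the inequalities (\ref{eq:fam1})--(\ref{eq:fam3}).
Every edge leaving a free $\alpha$-tree $T$ ends at a value outside $\alpha$, and $|\partial_GT|=\sum_{v\in T}\deg v-2(|T|-1)$.
The total argument of $Q_\alpha$ is therefore
\[
1+\frac{(q-2+\lambda)|T|-|\partial_GT|}{2}=\frac12\sum_{v\in T}(q+\lambda-\deg v).
\]
A vertex of color $a$ has no neighbor of color $a$, so the total argument of $R_{v,a}$ is $(1+\lambda)+(q-1)-\deg v$.
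This proves the lemma.
\end{proof}

\subsection{Positive Temperature}

We return to a general $p$ and to graphs of maximum degree at most $\Delta$.
As in the cluster algorithm of Wang, Swendsen and Koteck\'y \cite{WSK}, we introduce a random edge set.
Give the pair $(\sigma,\omega)$, where $\omega\subset E$, $\sigma$ extends the pinning and no edge of $\omega$ is monochromatic, a probability proportional to
\[
\lambda^{n_0(\sigma)}p^{|\omega|}(1-p)^{|E\setminus\omega|}.
\]
Then $\sigma$ has law $\mu$.
Given $\sigma$, the edges that are not monochromatic lie in $\omega$ independently with probability $p$.
Given $\omega$, the law of $\sigma$ is that of Section \ref{subsec:def} for the graph $(V,\omega)$.
Let $L_\omega$ be the operator of Definition \ref{defn:L} for this graph, and put
\[
\overline Lf(\sigma)=\E\bigl[L_\omega f(\sigma)\bigm|\sigma\bigr].
\]
Conditioning on $\omega$ shows that $\overline L$ is self-adjoint and positive semidefinite.
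Let $\overline Q_\alpha$ and $\overline R_{v,a}$ be the averages of $Q_\alpha$ and $R_{v,a}$ over $\omega$; their arguments may depend on $\omega$.
By (\ref{eq:diag}),
\begin{equation}
\label{eq:dirichlet}
\ip{f}{\overline Lf}=\sum_\alpha\overline Q_\alpha[\,|T|\,]+\sum_{v,a}\overline R_{v,a}[2].
\end{equation}

Averaging over $\omega$ decreases the norm of $L_\omega f$.
The following lemma bounds the share of a single edge in this loss:

\begin{lem}
\label{lem:edge}
For $e\in E$, put $\epsilon_e=p-\one_{e\in\omega}$ and
\[
I_e=p(1-p)\,\E\Bigl[\one_{e\text{ is not monochromatic}}\bigl(L_{\omega\cup\{e\}}f(\sigma)-L_{\omega\setminus\{e\}}f(\sigma)\bigr)^2\Bigr].
\]
Then
\[
I_e\leq\sum_\alpha\overline Q_\alpha\Bigl[\frac{|e\cap T|}{2}\,\epsilon_e\Bigr]+\sum_{v\in e\setminus\Lambda}\sum_a\overline R_{v,a}[\epsilon_e].
\]
\end{lem}
\begin{proof}
Let $e=uv$.
Fix $\omega$ on the other edges, and let $\omega^+$ and $\omega^-$ be the edge sets with and without $e$.
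There is a weight $w(\sigma)$, proportional to $\lambda^{n_0(\sigma)}$, such that $(\sigma,\omega^-)$ has probability $(1-p)w(\sigma)$ and $(\sigma,\omega^+)$ has probability $p\,w(\sigma)$ whenever these pairs are allowed.
If $e$ is not monochromatic, then $\sigma$ contributes $p(1-p)w(\sigma)(L_{\omega^+}f(\sigma)-L_{\omega^-}f(\sigma))^2$ to $I_e$.

Since $(1-p)p+p(p-1)=0$, two kinds of terms on the right-hand side cancel between $\omega^-$ and $\omega^+$.
They are the terms of $\overline Q_\alpha$ in which $e\not\subset\sigma^{-1}(\alpha)$, and the terms of $\overline R_{u,a}$ and $\overline R_{v,a}$ in which $e$ is not monochromatic.
We compare the other terms with $I_e$.

If both ends of $e$ are blank, then $L_{\omega^+}f(\sigma)=L_{\omega^-}f(\sigma)$.
Suppose that exactly one end is blank, say $\sigma(v)=0$ and $\sigma(u)=a$.
Then only $B_{v,a}f(\sigma)$ depends on the presence of $e$.
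Let $\sigma'$ be obtained by giving $v$ the color $a$.
The contribution of $\sigma$ is zero unless $(\sigma',\omega^-)$ is allowed, and then it is $p(1-p)\lambda w(\sigma')(f(\sigma')-f(\sigma))^2/4$.
This is the term of $\overline R_{v,a}[\epsilon_e]$ at $(\sigma',\omega^-)$.
All the remaining terms of $\overline R_{u,a}$ and $\overline R_{v,a}$ arise exactly once in this way.

If the ends of $e$ have the two colors of a pair $\alpha$, then only $A_\alpha f(\sigma)$ depends on the presence of $e$.
Let $C$ be an $\alpha$-cube for $\omega^-$ with $e\subset\sigma^{-1}(\alpha)$.
Let $C^+\subset C$ be the part on which $e$ is not monochromatic; it is a union of $\alpha$-cubes for $\omega^+$.
After division by $p(1-p)w$, it remains to prove that
\begin{equation}
\label{eq:cube}
\sum_{\sigma\in C^+}\bigl(A^-f(\sigma)-A^+f(\sigma)\bigr)^2+Q^+[\one_{e\subset T}]\leq Q^-\bigl[\,|e\cap T|/2\,\bigr].
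\end{equation}
Here $A^\pm$ is $A_\alpha$ for $\omega^\pm$, and $Q^-$ and $Q^+$ are the forms $Q_\alpha$ for $\omega^-$ on $C$ and for $\omega^+$ on $C^+$, with counting measure in place of $\mu$.

The free trees disjoint from $e$ are the same for $\omega^+$ and $\omega^-$.
By orthogonality we may assume that $f=\chi_{S_0}g$, where $S_0$ is a set of such trees and $g$ depends only on the signs of the free trees meeting $e$.
Put $t_0=|T_{S_0}|$, with $t_0=\infty$ if $S_0=\emptyset$, and $r_0=1/t_0$.
Say that a free tree $T$ meeting $e$ \emph{leads} if it precedes all members of $S_0$.
Put $r(T)=1/|T|$ if it leads and $r(T)=r_0$ otherwise.
Then
\begin{equation}
\label{eq:lead}
(r(T)-r_0)^2\leq\one_{T\text{ leads}}\;r(T)^2 .
\end{equation}
Let $T_1$ and $T_2$ be the components of $\sigma^{-1}(\alpha)$ containing $u$ and $v$ for $\omega^-$.
If neither is a free tree, both sides of (\ref{eq:cube}) vanish.

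Suppose that exactly one free tree meets $e$, say $T_1$, and write $g=x_0+x_1\xi_{T_1}$.
For $\omega^+$ the component containing $e$ has a cycle or a pinned vertex, so $Q^+[\one_{e\subset T}]=0$.
The left-hand side of (\ref{eq:cube}) is thus $|C^+|(r(T_1)-r_0)^2x_1^2$.
Moreover $|C^+|\leq|C|\cdot|e\cap T_1|/2$, since $|C^+|=|C|/2$ when $T_1\neq T_2$.
Now (\ref{eq:cube}) follows from (\ref{eq:lead}).

Finally, suppose that $T_1$ and $T_2$ are distinct free trees, of sizes $t_1$ and $t_2$, and that $T_1$ precedes $T_2$.
Then $T=T_1\cup T_2$ is a free tree for $\omega^+$.
Choose their signs $\xi_1,\xi_2$ so that $C^+=\{\xi_1=\xi_2\}$, and write
\[
g=x_0+x_1\xi_1+x_2\xi_2+x_3\xi_1\xi_2,\qquad r_i=r(T_i),\qquad r=r(T).
\]
Divide (\ref{eq:cube}) by $|C^+|=|C|/2$.
The terms containing $x_3$ are $(r_1-r_0)^2x_3^2$ on the left and $\one_{T_1\text{ leads}}\,r_1^2x_3^2$ on the right, and they are handled by (\ref{eq:lead}).
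With $X_i=r_ix_i$, what remains is
\[
\bigl((r_1-r)x_1+(r_2-r)x_2\bigr)^2+\one_{T\text{ leads}}\,r^2(x_1+x_2)^2\leq\sum_{i:\,T_i\text{ leads}}X_i^2 .
\]
If $T$ leads, then so do $T_1$ and $T_2$.
With $s=t_1/(t_1+t_2)$, the left-hand side is
\[
\bigl((1-s)X_1+sX_2\bigr)^2+\bigl(sX_1+(1-s)X_2\bigr)^2\leq X_1^2+X_2^2 .
\]
If $T$ does not lead, then $t_0\leq t_1+t_2$, and the left-hand side is the square of $\sum_{i:\,T_i\text{ leads}}(1-t_i/t_0)X_i$.
The coefficients are nonnegative and have sum at most one, so the inequality holds again.
\end{proof}

\subsection{A Variance Bound}

\begin{prop}
\label{prop:gap}
Suppose that $p\Delta\leq q$, and put $\gamma=(\lambda+q-p\Delta)/2$.
Then $\gamma\Var_\mu f\leq\ip{f}{\overline Lf}$ for every $f$.
If $f$ is $c$-Lipschitz, then
\[
\Var_\mu f\leq\frac{q+2\lambda}{2(\lambda+q-p\Delta)}\sum_{v\notin\Lambda}c_v^2 .
\]
\end{prop}
\begin{proof}
Given $\sigma$, the set $\omega$ has a product law.
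The Efron--Stein inequality therefore gives
\[
\|\overline Lf\|^2=\E\bigl[(L_\omega f)^2\bigr]-\E\bigl[\Var(L_\omega f\mid\sigma)\bigr]\geq\E\bigl[(L_\omega f)^2\bigr]-\sum_eI_e .
\]
Apply Lemma \ref{lem:hard} to each graph $(V,\omega)$ and Lemma \ref{lem:edge} to each edge.
Since $\sum_{e\ni v}\epsilon_e=p\deg_Gv-\deg_\omega v$, the degrees in $\omega$ cancel, and we obtain
\[
\|\overline Lf\|^2\geq\sum_\alpha\overline Q_\alpha\Bigl[\frac12\sum_{v\in T}(q+\lambda-p\deg_Gv)\Bigr]+\sum_{v,a}\overline R_{v,a}[q+\lambda-p\deg_Gv].
\]
By (\ref{eq:dirichlet}) this is at least $\gamma\ip{f}{\overline Lf}$, so every nonzero eigenvalue of $\overline L$ is at least $\gamma$.
If $\overline Lf=0$, then (\ref{eq:dirichlet}) shows that $f$ is unchanged when an unpinned vertex is made blank, so $f$ is constant on the support of $\mu$.
This proves the first claim.

Let $f$ be $c$-Lipschitz.
Exchanging the colors on a free tree $T$ changes $f$ by at most $\sum_{v\in T}c_v$.
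Hence on every $\alpha$-cube $C$,
\[
\sum_{S\neq\emptyset}\frac{\hat f_C(S)^2}{|T_S|}\leq\sum_T\frac1{|T|}\sum_{S\ni T}\hat f_C(S)^2\leq\sum_T\frac{1}{4|T|}\Bigl(\sum_{v\in T}c_v\Bigr)^2\leq\frac14\sum_T\sum_{v\in T}c_v^2 .
\]
Each color lies in $q-1$ pairs, and $\sum_a\overline R_{v,a}[2]\leq\lambda c_v^2/2$.
Thus (\ref{eq:dirichlet}) is at most $\frac14(q+2\lambda)\sum_{v\notin\Lambda}c_v^2$, and the second claim follows.
\end{proof}

\section{Lemmas for Characterization of Locality}
\label{sec:lemmas}

In this section we construct two sequences that converge to a regular tree, and we show that a partial coloring with few blank vertices is close to a coloring.

Let $d\geq3$.
Let $\pi$ be a probability distribution on $[q]^2$ with marginals $\pi_1$ and $\pi_2$, which is required to vanish on the diagonal if $p=1$.
With the convention $0\log0=0$, put
\begin{align*}
\Psi_d(\pi)&=\frac d2\Bigl(H(\pi)+\sum_i\pi(i,i)\log(1-p)\Bigr)-\frac{d-1}2\bigl(H(\pi_1)+H(\pi_2)\bigr),\\
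\Phi_d&=\log q+\frac d2\log\Bigl(1-\frac pq\Bigr).
\end{align*}
The next three lemmas are first moment computations of a standard kind; compare \cite{GSV}.

\begin{lem}
\label{lem:unstable}
We have $\max_\pi\Psi_d(\pi)\geq\Phi_d$, and the inequality is strict if $pd>q$.
\end{lem}
\begin{proof}
Let $\pi^0(i,j)=(1-p\one_{i=j})/(q(q-p))$, and let $u$ be uniform on $[q]$.
Then
\[
\Psi_d(\pi)=\Phi_d-\frac d2\KL{\pi}{\pi^0}+\frac{d-1}2\bigl(\KL{\pi_1}{u}+\KL{\pi_2}{u}\bigr).
\]
Choose $x\in\mathbb R^q$ with $\sum x_i=0$ and $\sum x_i^2=q$, and put $\pi(i,j)=\pi^0(i,j)(1+t(x_i-x_j))$ for small $t$.
With $\rho=q/(q-p)$, the marginals are $(1\pm t\rho x_i)/q$, and the mean of $(x_i-x_j)^2$ under $\pi^0$ is $2\rho$.
Therefore
\[
\Psi_d(\pi)=\Phi_d+\frac{\rho t^2}2\bigl((d-1)\rho-d\bigr)+O(t^3)=\Phi_d+\frac{\rho\,(pd-q)}{2(q-p)}\,t^2+O(t^3),
\]
which gives both claims.
\end{proof}

\begin{lem}
\label{lem:lower}
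For every $\pi$ there are bipartite graphs $G_k$ of maximum degree at most $d$, converging to the $d$-regular tree, such that $\liminf F(G_k)\geq\Psi_d(\pi)$.
\end{lem}
\begin{proof}
Take two sets of $n/2$ vertices, with $d$ half-edges at each vertex, and match the $N=dn/2$ half-edges of one side to those of the other uniformly at random.
Round $\pi$ to a distribution with values in $(2/n)\mathbb Z$, keeping its zeros.
There are $\exp(\frac n2(H(\pi_1)+H(\pi_2))+o(n))$ assignments of colors with frequencies $\pi_1$ and $\pi_2$ on the two sides.
For each of them, the probability that there are exactly $N\pi(i,j)$ edges with colors $(i,j)$ for all $i,j$ is
\[
\frac{\prod_i(N\pi_1(i))!\,\prod_j(N\pi_2(j))!}{N!\,\prod_{i,j}(N\pi(i,j))!}=\exp\bigl(N(H(\pi)-H(\pi_1)-H(\pi_2))+o(n)\bigr).
\]
Hence the random multigraph satisfies $\E Z_0\geq\exp(n\Psi_d(\pi)-o(n))$.

Fix $g$ and $\varepsilon>0$, and put $m=\lceil\varepsilon n\rceil$.
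Any $j$ prescribed pairs of half-edges occur with probability at most $(N-j)!/N!\leq(e/N)^j$, and there are at most $(nd^2)^\ell$ possible cycles of length $\ell$, double edges included.
The probability of having $m$ disjoint cycles of length at most $g$ is thus at most $(\sum_{\ell\leq g}(2ed)^\ell)^m/m!$.
This decays faster than any exponential in $n$, while $Z_0\leq q^n$.
So for large $n$ there is an outcome with $Z_0\geq\exp(n\Psi_d(\pi)-o(n))$ in which some set of at most $gm$ vertices meets all cycles of length at most $g$.
Replacing multiple edges by single edges does not decrease $Z_0$.
It remains to let $g\to\infty$ with $\varepsilon gd^g\to0$, taking $n$ large enough each time.
\end{proof}

\begin{lem}
\label{lem:upper}
Suppose that $p<1$ or $d\leq q+1$.
Then there are $d$-regular graphs $G_k$ with $Z_0(G_k)>0$, converging to the $d$-regular tree, such that $\limsup F(G_k)\leq\Phi_d$.
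\end{lem}
\begin{proof}
For even $n$, take a uniformly random perfect matching of $dn$ half-edges, $d$ at each of $n$ vertices.
By Stirling's formula, the assignments of colors whose oriented edges have a given symmetric empirical distribution $\pi$ contribute $\exp(n\Psi_d(\pi)+O(\log n))$ to $\E Z_0$.
There are polynomially many such $\pi$.
By (\ref{eq:DV}), each satisfies
\begin{align*}
\Psi_d(\pi)&=H(\pi_1)+\frac d2\Bigl(\sum_i\pi(i,i)\log(1-p)-\KL{\pi}{\pi_1\times\pi_1}\Bigr)\\
&\leq H(\pi_1)+\frac d2\log\Bigl(1-p\sum_i\pi_1(i)^2\Bigr)\leq\Phi_d .
\end{align*}
By Markov's inequality, $Z_0\leq\exp(n\Phi_d+\sqrt n)$ with probability tending to one.
The expected number of cycles of each fixed length is bounded, and the graph is simple and triangle-free with probability bounded away from zero \cite{Bol}.
It therefore suffices to check that, when $p=1$, almost all simple triangle-free outcomes are $q$-colorable.

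For $d\leq q$ this follows from Brooks' theorem, so let $d=q+1$.
Shi and Wormald \cite{SW1,SW2} proved that, with probability tending to one, a random $4$-regular graph is $3$-colorable and a random $5$- or $6$-regular graph is $4$-colorable.
For $d\geq7$, a theorem of Lov\'asz \cite{Lov} splits the vertices into two parts inducing maximum degrees at most $3$ and $d-4$.
Brooks' theorem colors these triangle-free parts with $3+(d-4)=q$ colors in total.
\end{proof}

For the last lemma of this section we need the following local form of Brooks' theorem:

\begin{thm}[Panconesi and Srinivasan \cite{PS}]
\label{thm:PS}
There is a constant $C_0=C_0(q)$ with the following property.
Let $J\neq K_{q+1}$ be a connected graph of maximum degree $q$, and let $v$ be a vertex of $J$.
Then any proper $q$-coloring of $J-v$ can be turned into one of $J$ by changing values only on a path that starts at $v$ and has at most $C_0\log|V(J)|$ vertices.
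\end{thm}

\begin{lem}
\label{lem:repair}
Let $G$ be $q$-colorable with maximum degree at most $q$.
Let $\sigma$ be a configuration with no monochromatic edge and at most $\delta n$ blank vertices, where $0<\delta\leq1$.
Then $\sigma$ differs from some proper $q$-coloring in at most $\beta(\delta)n$ vertices, where $\beta(\delta)=\delta(2C_0\log(e/\delta)+3)$.
\end{lem}
\begin{proof}
Suppose that there are $k\geq1$ blank vertices, and put $r=\lfloor C_0\log(n/k)\rfloor+1$.
We show that their number can be reduced by changing at most $2r+1$ values, without creating a monochromatic edge.

If two blank vertices are at distance at most $2r$, make a shortest path between them blank, and color its vertices greedily in order, except for the last one.
This is possible because each of them has a blank neighbor when its turn comes.

Otherwise the $r$-balls at the blank vertices are disjoint, so one of them, say the ball $J$ at $v$, has at most $n/k$ vertices.
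If $\deg v<q$, we color $v$ directly.
If $\deg v=q$, we apply Theorem \ref{thm:PS} to $J$.
The path has fewer than $r$ vertices, so all its neighbors in $G$ lie in $J$, and no edge of $G$ becomes monochromatic.

Repeating this step changes at most $\sum_{j=1}^k(2C_0\log(n/j)+3)\leq\beta(k/n)n$ values in total.
Since $\beta$ is increasing on $(0,1]$, the claim follows.
\end{proof}

\section{A Full Characterization of Locality}
\label{sec:main}

\subsection{The Statement}

Our main result is the following:

\begin{thm}
\label{thm:main}
Let $q\geq3$, $\Delta\geq3$ and $0<p\leq1$.
The free energy $F(G_k)$ converges for every convergent sequence $(G_k)$ of admissible graphs if and only if $p\Delta\leq q$.

In particular, the normalized logarithm of the number of proper $q$-colorings converges along every convergent sequence of $q$-colorable graphs of maximum degree at most $\Delta$ if and only if $q\geq\Delta$.
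\end{thm}

For the ``only if'' part, suppose that $p\Delta>q$ and put $d=\lfloor q/p\rfloor+1\leq\Delta$.
Note that $d=q+1$ if $p=1$.
Lemmas \ref{lem:unstable}--\ref{lem:upper} give two sequences of admissible graphs converging to the $d$-regular tree, one with $\liminf F>\Phi_d$ and one with $\limsup F\leq\Phi_d$.
Alternating between them gives a convergent sequence along which $F$ does not converge.

The remainder of the section proves the ``if'' part, so we assume that $p\Delta\leq q$.

\subsection{Some Lemmas}

\begin{defn}
\label{defn:tame}
Let $K,b>0$.
A probability measure $\mu$ on $\Sigma^V$ is \emph{$(K,b)$-tame} if every pinning $(\Lambda,\tau)$ satisfies the following conditions:
\begin{description}
\item[(T1)] $\Var_{\mu^\tau}f\leq K\sum_{v\notin\Lambda}c_v^2$ for every $c$ and every $c$-Lipschitz function $f$.
\item[(T2)] For all $v\in V$ and $a\in\Sigma$, the probability $\mu^\tau(\sigma(v)=a)$ is zero or at least $b$.
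\end{description}
\end{defn}

This property is inherited by the measures $\mu^\tau$.

\begin{lem}
\label{lem:tame}
For every $\lambda>0$ there are $K,b>0$ such that $\mu_\lambda$ is $(K,b)$-tame on every graph of maximum degree at most $\Delta$.
\end{lem}
\begin{proof}
Condition (T1) is Proposition \ref{prop:gap}.
For (T2), let $v$ be unpinned.
Every unpinned vertex is blank with probability at least $\lambda/(q+\lambda)$, whatever the other values are.
Hence all unpinned neighbors of $v$ are blank with probability at least $(\lambda/(q+\lambda))^\Delta$.
On this event the value $0$ has weight $\lambda$ at $v$, and a color that appears on $j\leq\Delta$ pinned neighbors has weight $(1-p)^j$.
The total weight is at most $q+\lambda$, and a color of weight zero is impossible at $v$ under the pinning.
This gives (T2).
\end{proof}

The next two lemmas pass from variance to entropy.
Results of this type are due to Chen, Liu and Vigoda \cite{CLV}, and inequality (\ref{eq:EI}) below is the entropic independence of Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV}.
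We give a direct proof, which eliminates the vertices in a greedily chosen order.

\begin{lem}
\label{lem:concentration}
Let $\mu$ be $(K,b)$-tame and put $\kappa=2K/b$.
Then every $c$-Lipschitz function $f$ and every probability measure $\nu\ll\mu$ satisfy
\[
|\E_\nu f-\E_\mu f|\leq\kappa\Bigl(2\KL{\nu}{\mu}\sum_vc_v^2\Bigr)^{1/2}.
\]
\end{lem}
\begin{proof}
We prove by induction on $|V\setminus\Lambda|$ that, under every $\mu^\tau$,
\begin{equation}
\label{eq:mgf}
\log\E\, e^{f-\E f}\leq\frac{\kappa^2}2\sum_{v\notin\Lambda}c_v^2 .
\end{equation}
This is trivial if $c_v=0$ for all $v\notin\Lambda$.
Otherwise put $g_v=\E[f\mid\sigma(v)]-\E f$ for $v\notin\Lambda$, with $g_v=0$ at impossible values of $\sigma(v)$, and let $\delta_v=\max|g_v|$.
The function $\sum_vg_v$ is Lipschitz with constants $2\delta_v$.
By (T2), the Cauchy--Schwarz inequality and (T1), with sums over $v\notin\Lambda$,
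\[
b\sum\delta_v^2\leq\sum\E g_v^2=\mathrm{Cov}\Bigl(f,\sum g_v\Bigr)\leq2K\Bigl(\sum c_v^2\Bigr)^{1/2}\Bigl(\sum\delta_v^2\Bigr)^{1/2}.
\]
Thus $\sum\delta_v^2\leq\kappa^2\sum c_v^2$, so some $v\notin\Lambda$ has $\delta_v\leq\kappa c_v$.
For this vertex, Hoeffding's lemma gives $\E e^{g_v}\leq e^{\kappa^2c_v^2/2}$.
Conditioning on $\sigma(v)$ and using the induction hypothesis proves (\ref{eq:mgf}).

Now take $\Lambda=\emptyset$, apply (\ref{eq:DV}) and (\ref{eq:mgf}) to $\pm s(f-\E_\mu f)$, and optimize over $s>0$.
\end{proof}

For $0<\theta<1$, a \emph{$\theta$-update} puts each vertex into a set $U$ independently with probability $\theta$, and resamples the values on $U$ from $\mu$ conditioned on the values outside $U$.

\begin{lem}
\label{lem:contraction}
Let $\mu$ be $(K,b)$-tame and put $C_1=8\kappa^2/b$.
If a $\theta$-update turns the law $\nu\ll\mu$ into $\nu'$, then
$\KL{\nu'}{\mu}\leq(1-\theta^{C_1})\KL{\nu}{\mu}$.
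\end{lem}
\begin{proof}
Let $t_v$ be the total variation distance between $\nu|_v$ and $\mu|_v$, and choose $X_v\subset\Sigma$ with $\nu|_v(X_v)-\mu|_v(X_v)=t_v$.
Lemma \ref{lem:concentration}, applied to $f=\sum_vt_v\one_{\sigma(v)\in X_v}$, gives $\sum t_v^2\leq2\kappa^2\KL{\nu}{\mu}$.
Relative entropy is at most the $\chi^2$-divergence, so $\KL{\nu|_v}{\mu|_v}\leq4t_v^2/b$ by (T2).
Hence
\begin{equation}
\label{eq:EI}
\sum_v\KL{\nu|_v}{\mu|_v}\leq C_1\KL{\nu}{\mu}.
\end{equation}

Put $k(\Lambda)=\KL{\nu|_\Lambda}{\mu|_\Lambda}$.
Apply (\ref{eq:EI}) to $\nu^\tau$ and $\mu^\tau$, and average over $\tau$ with law $\nu|_\Lambda$.
By the chain rule,
\[
\sum_{v\notin\Lambda}\bigl(k(\Lambda\cup\{v\})-k(\Lambda)\bigr)\leq C_1\bigl(k(V)-k(\Lambda)\bigr).
\]
Let $h(x)=\E k(\Lambda)$, where $\Lambda$ contains each vertex independently with probability $x$.
The expectation of the left-hand side is $(1-x)h'(x)$.
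Therefore $(h(1)-h(x))(1-x)^{-C_1}$ is nondecreasing on $[0,1)$.
Since $h(0)=0$, we get $h(1-\theta)\leq(1-\theta^{C_1})h(1)$.
Given $U$, the updated law has relative entropy $k(V\setminus U)$.
Convexity now gives $\KL{\nu'}{\mu}\leq h(1-\theta)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, First Step}
\label{subsec:first}

Let $(G_k)$ be a convergent sequence of admissible graphs.
A \emph{pattern} $P$ of radius $r$ is a rooted $r$-ball with a configuration on it.
Let $f_P(\sigma)$ be the proportion of vertices of $G$ whose $r$-ball, with the configuration $\sigma$, is isomorphic to $P$.
Balls of radius $r$ have at most $M=\Delta^{r+1}$ vertices, so $f_P$ is Lipschitz with all constants equal to $M/n$.

\begin{lem}
\label{lem:patterns}
For every $\lambda>0$ and every pattern $P$, the expectation $\E_{\mu_\lambda}f_P$ converges along $(G_k)$.
\end{lem}
\begin{proof}
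Let $G$ have maximum degree at most $\Delta$, and put $\theta=1/(2\Delta)$.
Start from the configuration $\sigma_0$ in which all vertices are blank.
Perform independent $\theta$-updates for $\mu_\lambda$, with sets $U_1,U_2,\dots$, and let $\sigma_t$ be the result of $t$ updates.
The law of $\sigma_0$ has relative entropy $\log(Z_\lambda/\lambda^n)\leq n\log(1+q/\lambda)$.
By Lemmas \ref{lem:tame}--\ref{lem:contraction},
\begin{equation}
\label{eq:approx}
|\E f_P(\sigma_t)-\E_{\mu_\lambda}f_P|\leq\kappa M\bigl(2(1-\theta^{C_1})^t\log(1+q/\lambda)\bigr)^{1/2}.
\end{equation}
This tends to zero as $t\to\infty$, uniformly in $G$.
It thus suffices to show that $\E f_P(\sigma_t)$ converges along $(G_k)$ for each fixed $t$.

Fix a vertex $v$, and let $Y_t$ be its $r$-ball.
For $j=t,\dots,1$, obtain $Y_{j-1}$ from $Y_j$ by adding every component of $U_j$ that meets $Y_j$, together with its neighbors.
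The components of $U_j$ are resampled independently given the values on their neighbors.
Hence, given the sets $U_j$, the law of $\sigma_t$ on $Y_t$ is determined by the subgraph $Y_0$ and the sets $U_j\cap Y_0$.

The component of $U_j$ containing a given vertex, taken to be empty if the vertex is not in $U_j$, has expected size at most $\sum_{i\geq0}\Delta^i\theta^{i+1}=1/\Delta$.
A connected set of size $s$ and its neighbors have at most $\Delta s+1$ vertices together.
Since $U_j$ is independent of $Y_j$, we get $\E|Y_{j-1}|\leq2\E|Y_j|$, and so $\E|Y_0|\leq2^tM$.

The set $Y_0$ is connected and contains $v$.
So for every integer $\ell>r$, it lies within distance $\ell-1$ of $v$ except with probability at most $2^tM/\ell$.
Consequently the probability of seeing $P$ at $v$ in $\sigma_t$ is within $2^tM/\ell$ of a number that depends only on the isomorphism type of the $\ell$-ball at $v$.
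The average of these numbers over $v$ converges along $(G_k)$.
Since $\ell$ is arbitrary, so does $\E f_P(\sigma_t)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, Second Step}

Put $F_\lambda(G)=\frac1n\log Z_\lambda(G)$.

\begin{lem}
\label{lem:Flambda}
For every $\lambda>0$, the sequence $F_\lambda(G_k)$ converges.
\end{lem}
\begin{proof}
Let $\rho_x(G)$ be the expected proportion of vertices that are not blank under $\mu_x$.
The function $F_x(G)-\log x$ has derivative $-\rho_x(G)/x$ and tends to zero as $x\to\infty$.
Therefore
\[
F_\lambda(G)=\log\lambda+\int_\lambda^\infty\frac{\rho_x(G)}x\,dx .
\]
We have $0\leq\rho_x(G)\leq q/(q+x)$, and $\rho_x(G_k)$ converges for each $x>0$ by Lemma \ref{lem:patterns}.
The claim follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, Final Step}
\label{subsec:final}

By Lemma \ref{lem:Flambda}, it is enough to show that $F_\lambda(G)\to F(G)$ as $\lambda\to0$, uniformly over admissible graphs.
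We have $F_\lambda\geq F$, so only an upper bound is needed.

First, suppose that $p<1$ or $\Delta<q$.
Put $\lambda'=\lambda(1-p)^{-\Delta}$ if $p<1$, and $\lambda'=\lambda$ if $p=1$.
Complete each configuration $\sigma$ of positive weight to a configuration $\overline\sigma$ without blank vertices, by coloring its blank vertices one at a time.
When $p=1$, we always choose a color absent from the neighbors, which exists since $\Delta<q$.
Then $W_\lambda(\sigma)\leq(\lambda')^{n_0(\sigma)}W_0(\overline\sigma)$, and $\sigma$ is determined by $\overline\sigma$ and its set of blank vertices.
Hence every $\eta\in[q]^V$ satisfies
\begin{equation}
\label{eq:completion}
\sum_{\sigma:\,\overline\sigma=\eta}W_\lambda(\sigma)\leq(1+\lambda')^nW_0(\eta).
\end{equation}
Summing over $\eta$ gives $F_\lambda(G)\leq F(G)+\lambda'$.

Secondly, suppose that $p=1$ and $\Delta=q$.
Given $\varepsilon>0$, choose $\delta>0$ so small that $\beta=\beta(\delta)$ in Lemma \ref{lem:repair} satisfies $\beta\leq1/2$ and
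\[
-\beta\log\beta-(1-\beta)\log(1-\beta)+\beta\log q\leq\varepsilon .
\]
At most $e^{\varepsilon n}$ configurations differ from a given one in at most $\beta n$ vertices.
By Lemma \ref{lem:repair}, there are thus at most $e^{\varepsilon n}Z_0(G)$ configurations of positive weight with at most $\delta n$ blank vertices.
Let $\lambda\leq(q+1)^{-1/\delta}$.
Then each of these has weight at most one, and all other configurations have total weight at most $(q+1)^n\lambda^{\delta n}\leq1\leq Z_0(G)$.
It follows that $Z_\lambda(G)\leq2e^{\varepsilon n}Z_0(G)$.
Applying this to the disjoint union of arbitrarily many copies of $G$ removes the factor $2$, and gives $F_\lambda(G)\leq F(G)+\varepsilon$.

This completes the proof of Theorem \ref{thm:main}.

\section{Special Cases}
\label{sec:special}

We begin with the case of strict inequality, where the random coloring itself has a local limit.
For proper colorings this is the range $q\geq\Delta+1$.

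\begin{prop}
\label{prop:measure}
Suppose that $p\Delta<q$.
Then $\E_{\mu_0}f_P$ converges for every pattern $P$, along every convergent sequence of graphs of maximum degree at most $\Delta$.
\end{prop}
\begin{proof}
We first check that $\mu_0$ is tame with constants independent of the graph.
Letting $\lambda\to0$ in Proposition \ref{prop:gap} gives (T1) with $K=q/(2(q-p\Delta))$.
If $p<1$, then (T2) holds with $b=(1-p)^\Delta/q$.
If $p=1$, let $v$ be unpinned and let $a$ be a color absent from its pinned neighbors.
From any coloring we reach one with $\sigma(v)=a$ by giving $v$ this color and recoloring its unpinned neighbors greedily.
This map is at most $q^{\Delta+1}$-to-one, so (T2) holds with $b=q^{-\Delta-1}$.

Let $\sigma$ have law $\mu_\lambda$, and let $\nu$ be the law of its completion $\overline\sigma$ from Section \ref{subsec:final}.
By (\ref{eq:completion}), we have $\KL{\nu}{\mu_0}\leq\lambda'n$.
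Each vertex of $\sigma$ is blank with probability at most $\lambda'$.
Lemma \ref{lem:concentration} for $\mu_0$ therefore gives
\[
|\E_{\mu_\lambda}f_P-\E_{\mu_0}f_P|\leq M\lambda'+\kappa M\sqrt{2\lambda'},
\]
where $\kappa$ does not depend on $\lambda$ or on the graph.
The claim now follows from Lemma \ref{lem:patterns}.
\end{proof}

Our argument does not decide whether Proposition \ref{prop:measure} also holds when $p\Delta=q$.

Next, for regular graphs of large girth the limit can be computed:

\begin{cor}
\label{cor:girth}
Let $d\geq3$ and $pd\leq q$.
Every sequence of $d$-regular graphs with girth tending to infinity satisfies
\[
F(G_k)\to\log q+\frac d2\log\Bigl(1-\frac pq\Bigr).
\]
\end{cor}
\begin{proof}
Take $\Delta=d$.
All but finitely many of the graphs are admissible, by Brooks' theorem.
By Theorem \ref{thm:main}, all admissible sequences converging to the $d$-regular tree have the same limit, since any two can be interleaved.
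This limit is at least $\Phi_d$ by Lemmas \ref{lem:unstable} and \ref{lem:lower}, and at most $\Phi_d$ by Lemma \ref{lem:upper}.
\end{proof}

For colorings with $q\geq d+1$, this is the theorem of Bandyopadhyay and Gamarnik \cite{BG}.
The case $q=d=3$ says that \emph{every} cubic graph on $n$ vertices has $(\sqrt{8/3}+o(1))^n$ proper $3$-colorings as its girth tends to infinity.

Finally, we state the theorem in terms of estimation:

\begin{cor}
Suppose that $p\Delta\leq q$.
For every $\varepsilon>0$ there are $r$ and $N$ such that the free energy of any admissible graph can be estimated within $\varepsilon$, with probability at least $1-\varepsilon$, from the $r$-balls at $N$ independent random vertices.
\end{cor}
\begin{proof}
There are $r$ and $\delta>0$ such that $|F(G)-F(G')|\leq\varepsilon$ whenever the distributions of $r$-balls in admissible graphs $G$ and $G'$ are within $2\delta$ in total variation.
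Otherwise, take counterexamples $(G_k,G_k')$ for $r=k$ and $\delta=1/k$, pass to a subsequence on which $(G_k)$ is convergent, and interleave the two sequences; this contradicts Theorem \ref{thm:main}.
For $N$ large enough, the empirical distribution of the sampled balls is within $\delta$ of the true one with probability at least $1-\varepsilon$.
As the estimate, take the free energy of any admissible graph whose distribution of $r$-balls is within $\delta$ of the empirical one.
\end{proof}

\end{document}
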